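\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{slogan}[proposition]{Slogan}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\TT}{\mathbb T}
\newcommand{\WW}{\mathbb W}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
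\newcommand{\cP}{\mathcal P}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Catperf}{\mathsf{Cat}^{\mathsf{perf}}}
\newcommand{\SC}{\mathsf{SC}}
\newcommand{\Cyc}{\mathsf{Cyc}}
\newcommand{\Temp}{\mathsf{Temp}}
\newcommand{\Dgm}{\mathsf{Dgm}}
\newcommand{\Mot}{\mathsf{Mot}}
\newcommand{\Th}{\mathsf{Th}}
\newcommand{\THH}{\mathsf{THH}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\K}{\mathsf K}
\newcommand{\KU}{\mathsf{KU}}
\newcommand{\THHt}{\THH^{\mathsf{temp}}}
\newcommand{\TCt}{\TC^{\mathsf{temp}}}
\newcommand{\rb}{\bar\rho}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{The universal refinement of the cyclotomic trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
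We determine the universal structure carried by topological Hochschild homology, with no boundedness hypothesis. It is that of a \emph{tempered cyclotomic spectrum}: a prespectrum indexed by polynomial functions on the circle, on which the self-coverings of the circle act. These objects model the localization of all stable $\infty$-categories at the $\THH$-equivalences. The structure is strictly finer than a cyclotomic structure, and the cyclotomic trace factors through a strictly finer invariant, which is the best possible approximation to algebraic K-theory that inverts $\THH$-equivalences. This invariant agrees with $\TC$ over every field, differs from it for $\KU$, and detects K-theory classes that $\TC$ misses.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}

Ayala, Mazel-Gee and Rozenblyum lift $\THH$ of an arbitrary spectrally enriched $\infty$-category to the $\infty$-category $\Cyc$ of cyclotomic spectra, and they lift the Dennis trace to a map $\K\to\TC$ \cite[Theorems B and D]{AMR}. Both lifts are obtained by linearizing diagonal maps of spaces, organized by the coverings of the circle.

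We ask whether these two theorems are optimal. Call a functor a \bit{$\THH$-equivalence} if it induces an equivalence on $\THH$. Is the cyclotomic structure all of the natural structure on $\THH$? Is $\TC$ the closest approximation to $\K$ that inverts $\THH$-equivalences? We show that the answer to both questions is no, and we find the optimal statements.

\begin{slogan}\label{slogan}
A cyclotomic structure linearizes the $r$-fold diagonal maps one $r$ at a time. Linearizing them all at once retains more information, and nothing further can be retained.
\end{slogan}

\subsection{The geometry of a tempered structure}

Let $\TT\subset\CC$ be the unit circle, and let $\WW$ be the topological monoid of its self-coverings $f(z)=uz^r$, where $u\in\TT$ and $r\geq1$. Write $H_{m,n}$ for the complex span of $z^m,\dots,z^{n-1}$, and put $H_m=H_{0,m}$. Precomposition with $f$ carries $H_{m,n}$ into $H_{rm,rn}$.

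\begin{definition}\label{def:temp}
A \bit{tempered cyclotomic spectrum} $E$ consists of
\begin{itemize}
\item based spaces $E_0,E_1,\dots$ and maps $S^{H_{m,m+1}}\wedge E_m\to E_{m+1}$, whose iterates $S^{H_{m,n}}\wedge E_m\to E_n$ we write as $h\wedge x\mapsto h\cdot x$, and
\item based maps $f^*\colon E_m\to E_{rm}$ for each $f\in\WW$ of degree $r$, depending continuously on $f$,
\end{itemize}
such that
\[
\mathrm{id}^*=\mathrm{id},\qquad (f\circ g)^*=g^*f^*,\qquad f^*(h\cdot x)=(h\circ f)\cdot f^*x .
\]
We write $\Temp$ for the $\infty$-category obtained by inverting the maps that induce isomorphisms on $\colim_m\pi_{*+2m}E_m$, and $UE$ for the spectrum associated to the prespectrum $(E_m)$.
\end{definition}

Rotations give $UE$ an action of $\TT$, and the covering $z^r$ gives a map $E_m\to(E_{rm})^{C_r}$. As a representation of $C_r$, the space $H_{rm}$ is $\CC^m\oplus m\rb_r$, where $\rb_r$ is the reduced complex regular representation. So a class of $Y=UE$ which is represented in $E_m$ has an $r$-fold diagonal in $(Y\otimes S^{m\rb_r})^{hC_r}$.

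The colimit of these spectra along the inclusion $a\colon S^0\to S^{\rb_r}$ is the generalized Tate construction $Y^{\tau C_r}$. A cyclotomic structure records the diagonals in the product over $r$ of these colimits. But a single $m$ serves for every $r$, so the diagonals lie in the \bit{tempered Tate construction}
\begin{equation}\label{eq:theta}
\Theta Y=\colim_m\ \prod_{r\geq2}(Y\otimes S^{m\rb_r})^{hC_r}.
\end{equation}
This exchange of a colimit with a product is the extra information in Slogan \ref{slogan}.

\subsection{Main theorems}

Write $\Cat(\Sp)$ for the $\infty$-category of small spectrally enriched $\infty$-categories, and $\Catperf$ for that of small idempotent-complete stable ones.

\begin{maintheorem}[The universal structure on $\THH$]\label{A}
\leavevmode
\begin{enumerate}
\item The $\infty$-category $\Temp$ is presentable and stable, and $U$ is conservative and preserves colimits. The functor $\THH$, with its $\TT$-action, lifts to
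\[
\THHt\colon\Cat(\Sp)\longrightarrow\Temp .
\]
\item Let $\cD$ be presentable and stable, and let $u\colon\cD\to\Sp$ be conservative and preserve colimits. Then composition with $\THHt$ is an equivalence from the space of colimit-preserving functors $\Temp\to\cD$ over $\Sp$ to the space of lifts of $\THH\colon\Cat(\Sp)\to\Sp$ through $u$.
\item The functor $\THHt$ induces an equivalence of $\infty$-categories
\[
\Catperf[\{\THH\text{-equivalences}\}^{-1}]\xrightarrow{\ \sim\ }\Temp .
\]
\end{enumerate}
\end{maintheorem}

Applied to the lift of \cite[Theorem B]{AMR}, part (2) gives a forgetful functor $\Temp\to\Cyc$, which we leave implicit. For $X\in\Temp$ put
\[
\TCt(X)=\map_{\Temp}(\THHt(\Sph),X),
\]
and put $\TCt(\cC)=\TCt(\THHt(\cC))$. The forgetful functor induces a map $\TCt\to\TC$.

\begin{maintheorem}[The universal trace]\label{B}
\leavevmode
\begin{enumerate}
\item On $\Catperf$, the cyclotomic trace factors as $\K\to\TCt\to\TC$. We call the first map the \bit{tempered trace}.
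\item If $F\colon\Catperf\to\Sp$ is any functor that inverts $\THH$-equivalences, then $\Map(\TCt,F)\to\Map(\K,F)$ is an equivalence.
\item Every $\cC\in\Catperf$ admits a $\THH$-equivalence $\cC\to\cC'$ for which $\K(\cC')\to\TCt(\cC')$ is an equivalence. In particular, a class in $\K_*(\cC)$ has zero tempered trace if and only if some $\THH$-equivalence kills it.
\end{enumerate}
\end{maintheorem}

The construction \eqref{eq:theta} refines to an exact endofunctor of spectra with $\TT$-action, and it often computes $\TCt$.

\begin{maintheorem}[A formula for $\TCt$]\label{C}
\leavevmode
\begin{enumerate}
\item If $\Theta\Theta\THH(\cC)=0$, there is a natural fiber sequence
\[
\TCt(\cC)\longrightarrow\THH(\cC)^{h\TT}\longrightarrow(\Theta\THH(\cC))^{h\TT}.
\]
\item If $\cC$ is linear over a field, then this hypothesis holds and $\TCt(\cC)\to\TC(\cC)$ is an equivalence.
\end{enumerate}
\end{maintheorem}

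The last theorem shows that Theorems \ref{A} and \ref{B} are strict refinements.

\begin{maintheorem}[Strictness]\label{D}
\leavevmode
\begin{enumerate}
\item For every $\cC$ and every $x\in\pi_n\THH(\cC)$ there is an $m$ such that, for all $r$, the image of $x$ under the cyclotomic structure map $\sigma_r$ lifts to
\[
\pi_n\big(\tau_{\geq n-2m(r-1)}\THH(\cC)\big)^{\tau C_r}.
\]
There is a cyclotomic spectrum that violates this condition, and so is not of the form $\THH(\cC)$.
\item The map $\TCt(\KU)\to\TC(\KU)$ is not an equivalence.
\item There is a $\cC\in\Catperf$ such that $\TC_n(\cC)=0$ for all $n>0$, the tempered trace of $\cC$ is an equivalence, and $\K_n(\cC)\neq0$ for infinitely many $n>0$.
\end{enumerate}
\end{maintheorem}

\subsection{Miscellaneous remarks}

\begin{remark}
The closest earlier results that we know are the following. Ramzi \cite{Ram}, and independently Efimov, proved that the endomorphism spectrum of the functor $\THH$ is $\Sph[\TT]$. Blumberg, Gepner and Tabuada \cite{BGT,BGT2} characterized the cyclotomic trace among maps with the given target $\TC$, whereas Theorem \ref{B} characterizes the target. Efimov \cite{Ef} showed that $\TC$ of connective rings is corepresentable in localizing motives. He also obtains refinements of negative cyclic homology from the rigidity of motives, which is a different construction from ours. Ramzi, Sosnilo and Winges \cite{RSW} proved that localizing motives form a localization of $\Catperf$, and we use their theorem to deduce part (3) of Theorem \ref{A} from part (2).
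\end{remark}

\begin{remark}
Several ideas are borrowed. Definition \ref{def:temp} is a relative of the cyclotomic prespectra of Hesselholt and Madsen \cite{HM} and of the op-precyclotomic spectra of \cite{ABGHLM}. The nerve in \S\ref{sec:nerve} combines B\"okstedt's model for $\THH$ with Goodwillie's epicyclic category, and it is a point-set counterpart of the diagonal package of \cite{AMR}. The comparison arguments in \S\S\ref{sec:index}--\ref{sec:nerve} are patterned on \cite{MMSS} and \cite{Sh}. The tower of free algebras in \S\ref{sec:tate} appears in Ramzi's formulation \cite{Ram} of the Dundas--McCarthy theorem \cite{DM,HNS}, although we do not use that theorem.
\end{remark}

\begin{remark}
The word \emph{tempered} comes from the example of $\KU$. There the group $\pi_0\prod_r\THH(\KU)^{\tau C_r}$ consists of all sequences $x_r\in\QQ_p(\zeta_r)$ indexed by the prime powers $r=p^k$. Its subgroup $\pi_0\Theta\THH(\KU)$ consists of those of polynomial growth: $|x_r|_p\leq r^m$ for some $m$ and all $r$.
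\end{remark}

\begin{remark}
Theorems \ref{A} and \ref{B} have no hypotheses, but the closed formula of Theorem \ref{C} does. In general we describe $\TCt$ only as a derived functor of $\WW$-fixed points (Remark \ref{rem:W}). The field in Theorem \ref{C} cannot be replaced by $\ZZ$ (Remark \ref{rem:Z}). The difference between $\TCt$ and $\TC$ is a phenomenon of unbounded spectra (Proposition \ref{prop:bounded}).
\end{remark}

\subsection{Outline}

Part 1 proves Theorem \ref{A}. In \S\ref{sec:index} we give three presentations of $\Temp$, in \S\ref{sec:nerve} we construct $\THHt$, and in \S\ref{sec:universal} we prove that it is universal. Part 2 proves Theorems \ref{B}, \ref{C} and \ref{D}, in \S\S\ref{sec:trace}, \ref{sec:tate} and \ref{sec:strict} respectively.

\subsection{Notation and conventions}\label{conventions}

\begin{enumerate}
\item Spaces are compactly generated. Topological categories are regarded as $\infty$-categories, and colimits over them are homotopy colimits. We write $\Map$ for mapping spaces, $\map$ for mapping spectra, and $\Sp^{h\TT}=\Fun(B\TT,\Sp)$. K-theory is nonconnective.

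\item We write $\cI$ for the topological category of finite-dimensional real inner product spaces and isometric embeddings. The Thom space of the orthogonal complement bundle over $\cI(V,V')$ is denoted $O(V,V')$. An orthogonal spectrum is a based continuous functor on $O$, and $F_V=O(V,-)$ is a model for $S^{-V}$. Essentially small categories are tacitly replaced by small ones.

\item We use the descriptions of $\Cyc$ and $\TC$ in \cite[Theorems A and C]{AMR}, proved in \cite{AMRc}. A cyclotomic structure on $Y\in\Sp^{h\TT}$ consists of equivariant maps $\sigma_r\colon Y\to Y^{\tau C_r}$ for $r\geq2$, together with coherence data. For each word $(r_1,\dots,r_k)$ of integers $\geq2$ with $k\geq2$, these data fill a cube whose terminal vertex is $Y^{\tau C_{r_1}\cdots\tau C_{r_k}}$. The spectrum $\TC(Y)=\map_\Cyc(\Sph,Y)$ is a limit of the spectra $(Y^{\tau C_{r_1}\cdots\tau C_{r_k}})^{h\TT}$, over a category of words whose nonidentity morphisms increase length.

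Suppose that $(Y^{\tau C_r})^{\tau C_s}=0$ for all $r,s\geq2$. Then the $\sigma_r$ can be chosen freely, and the diagram is right Kan extended from the words of length at most one. Hence
\begin{equation}\label{eq:TC}
\TC(Y)\simeq\fib\Big(\sigma-\mathrm{can}\colon Y^{h\TT}\to\prod_{r\geq2}(Y^{\tau C_r})^{h\TT}\Big).
\end{equation}
\end{enumerate}

\part{The tempered structure on $\THH$}

The construction of $\THH$ involves marked points on a circle, while Definition \ref{def:temp} involves Fourier modes. Both give rise to flat bundles on the circle, and we use these to pass from one to the other. We then construct $\THHt$ and prove its universal property in terms of marked points.

\section{Three indexing categories}\label{sec:index}

\subsection{Flat bundles}

We define a topological category $\cF$. An object is a real inner product space $A$ with an isometric automorphism $\tau$, subject to two conditions: $A\otimes\CC$ is the direct sum of the eigenspaces for roots of unity, and the dimensions of these eigenspaces are \emph{bounded}. One may think of a flat bundle on the circle with monodromy $\tau$.

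A morphism $A\to B$ is a class of triples $(r,s,\alpha)$. Here $r\geq1$ is an integer, $s\in\RR$, and $\alpha\colon A\to B$ is a positive multiple of an isometric embedding with $\alpha\tau^r=\tau\alpha$. The equivalence relation and the composition law are
\[
(r,s,\alpha)\sim(r,s+1,\alpha\tau),\qquad
(r',s',\alpha')\circ(r,s,\alpha)=(rr',s+rs',\alpha'\alpha).
\]
The maps $\alpha$ carry the topology of pointwise convergence. We say that $(r,s,\alpha)$ has \emph{degree} $r$ and \emph{lies over} $e^{2\pi is}z^r\in\WW$.

\subsection{Diagrams}

An \bit{indexing category} is a small topological category $\cA$ with a continuous functor $\beta\colon\cA\to\cF$. Write $\cA_0\subset\cA_1\subset\cA$ for the subcategories of morphisms over the identity and of morphisms of degree one. Write $\Gamma(a)=(\beta a)^\tau$, a finite-dimensional space.

There is a vector bundle $\xi$ on $\cA(a,b)$ whose fiber at a morphism with image $(r,s,\alpha)$ is the orthogonal complement of $\alpha((\beta a)^{\tau^r})$ in $\Gamma(b)$. Its Thom spaces form a category $\Th\cA$ enriched in based spaces, with composition
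\[
(\mu',v')\circ(\mu,v)=(\mu'\mu,\ v'+\alpha'v).
\]
To see that the right side lies in $\xi$, note that the invariant vector $v$ is orthogonal to the invariants of the $\tau$-stable subspace $\alpha((\beta a)^{\tau^{rr'}})$, hence to all of it. Moreover $v'$ is orthogonal to $\alpha'((\beta b)^{\tau^{r'}})$, which contains both the image of that subspace and $\alpha'v$. This also shows that $(v',v)\mapsto v'+\alpha'v$ is injective, so it extends to Thom spaces.

Let $\Dgm(\cA)$ be the $\infty$-category of based continuous functors from $\Th\cA$ to orthogonal spectra, with the objectwise stable equivalences inverted. It is the $\infty$-category of modules over a spectral category \cite[\S\S6--7]{SS}. So it is presentable and stable, its limits and colimits are objectwise, and it is generated by the objects $h_a=\Sigma^\infty\Th\cA(a,-)$, which corepresent evaluation. Restriction $\beta^*\colon\Dgm(\cF)\to\Dgm(\cA)$ has a left adjoint $\beta_!$ with $\beta_!h_a=h_{\beta a}$.

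For a morphism of degree one we have $\Gamma(b)=\xi\oplus\alpha\Gamma(a)$. Hence $a\mapsto\Omega^{\Gamma(a)}E(a)$ is a functor on $\cA_1$ for any diagram $E$. Define
\[
UE=\colim_{a\in\cA_0}\Omega^{\Gamma(a)}E(a).
\]
In our three examples the functor $\cA_1\to B\TT$ is a fiber bundle on morphism spaces, with fiber $\cA_0$. Left Kan extension along it makes $U$ a colimit-preserving functor to $\Sp^{h\TT}$.

Let $\Temp(\cA)$ be the localization of $\Dgm(\cA)$ at the maps inverted by $U$. It is an accessible localization \cite[5.5.4.15--16]{HTT} and an exact one. So $\Temp(\cA)$ is presentable and stable, and $U$ descends to a conservative colimit-preserving functor on it.

\subsection{Polynomials}

Let $\cP$ have objects the integers $m\geq0$, and morphisms $m\to n$ the $f\in\WW$ with $m\deg f\leq n$. The composite of $f$ followed by $g$ is $f\circ g$. Let $\beta(m)$ be the complex vector space with orthonormal basis the symbols $z^x$ for $x\in\QQ\cap[0,m)$, and let $\tau z^x=e^{2\pi ix}z^x$. Send $f=e^{2\pi is}z^r$ to $(r,s,\alpha)$, where $\alpha z^x=e^{2\pi isx}z^{rx}$.

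Then $\Gamma(m)=H_m$, and the fiber of $\xi$ at $f\colon m\to n$ is $H_{rm,n}$. Thus a based continuous functor from $\Th\cP$ to based spaces is exactly a tempered cyclotomic spectrum, with $(f,h)$ acting by $x\mapsto h\cdot f^*x$.

\begin{lemma}\label{lem:spaces}
There is an equivalence $\Temp\simeq\Temp(\cP)$ compatible with $U$.
\end{lemma}

\begin{proof}
Consider the objectwise derived adjunction $\Sigma^\infty\dashv\Omega^\infty$ between diagrams of based spaces and of spectra. On both sides we invert the isomorphisms on $\colim_m\pi_{*+2m}E_m$. The functor $\Omega^\infty$ does not change these groups. The unit is an isomorphism on them, since they are the homotopy groups of $\colim_m\Sigma^{-2m}\Sigma^\infty E_m$. By a triangle identity so is the counit. So the adjunction descends to an equivalence of localizations.
\end{proof}

\subsection{Marked circles}

An object of $\cJ$ is a tuple $j=(n;V)$, where $n\geq1$ and $(V_e)_{e\in\ZZ}$ is an $n$-periodic sequence of objects of $\cI$. We picture a circle with vertices $\ZZ/n$, whose edge from $e$ to $e+1$ is labeled by $V_e$. A morphism $(n;V)\to(n';V')$ consists of
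\begin{itemize}
\item an integer $r\geq1$ and a number $s\in\RR$,
\item a nondecreasing map $\varphi\colon\ZZ\to\ZZ$ with $\varphi(d+n')=\varphi(d)+rn$, and
\item isometric embeddings $\alpha_d\colon\bigoplus_{\varphi(d)\leq e<\varphi(d+1)}V_e\to V'_d$, which are $n'$-periodic in $d$.
\end{itemize}
We identify $(s,\varphi)$ with $(s+1,\varphi+n)$. The pairs $(r,s)$ compose as in $\cF$, the maps $\varphi$ compose as $\varphi\circ\varphi'$, and the embeddings compose by direct sum and composition.

Let $\beta(j)$ be the space of sequences $(v_e\in V_e)_{e\in\ZZ}$ which are $kn$-periodic for some $k\geq1$, with
\[
|v|^2=\frac1k\sum_{0\leq e<kn}|v_e|^2,\qquad(\tau v)_e=v_{e+n}.
\]
Every root of unity has multiplicity $\sum_{e\in\ZZ/n}\dim V_e$. A morphism of $\cJ$ is sent to $(r,s,\alpha)$, where $(\alpha v)_d=\alpha_d((v_e)_{\varphi(d)\leq e<\varphi(d+1)})$. This $\alpha$ multiplies norms by $\sqrt r$.

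Here $\Gamma(j)=\bigoplus_{e\in\ZZ/n}V_e$, and $\xi$ is the sum of the orthogonal complements of the $\alpha_d$. Since $\ZZ$ acts freely on the maps $\varphi$, forgetting $s$ is a homotopy equivalence
\begin{equation}\label{eq:ThJ}
\Th\cJ(j,j')\xrightarrow{\ \sim\ }\bigvee_{r\geq1}\ \bigvee_{\varphi\bmod n}\ \bigwedge_{d\in\ZZ/n'}O\Big(\bigoplus_{\varphi(d)\leq e<\varphi(d+1)}V_e,\ V'_d\Big).
\end{equation}

In $\cJ_0$ we may normalize $s=0$. Remembering only $\varphi$ then makes $\cJ_0$ a cocartesian fibration over the opposite of the paracyclic category, with fibers $\cI^n$. Recall that $\Delta^{\mathrm{op}}$ is cofinal in this base \cite[Appendix B]{NS}; in particular the base is weakly contractible.

\subsection{The comparison}

Let $\cA$ be $\cP$ or $\cJ$.

\begin{lemma}\label{lem:cofinal}
For every $A\in\cF$, the space $\colim_{b\in\cA_0}\cF_0(A,\beta b)$ is contractible. Hence $\cA_0\to\cF_0$ is cofinal, and $U\beta^*\simeq U$ as functors to $\Sp^{h\TT}$.
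\end{lemma}

\begin{proof}
Up to a contractible scaling factor, $\cF_0(A,B)$ is a product of real and complex Stiefel manifolds, one for each root of unity up to conjugation. The multiplicities in $A$ are bounded. So the connectivity of this product tends to infinity with the least multiplicity in $B$. This proves the first claim for $\cP$, since $\cP_0$ is the poset of integers $m\geq0$.

The sequence $(\RR^k,\dots,\RR^k)_k$ is cofinal in $\cI^n$, again by the connectivity of Stiefel manifolds. So the same argument shows that the colimit over each fiber of $\cJ_0$ is contractible. As the base is weakly contractible, the first claim holds for $\cJ$. Cofinality follows from \cite[4.1.3.1]{HTT}. The resulting equivalence is equivariant because $\cA_1\to\cF_1$ is a functor over $B\TT$.
\end{proof}

\begin{lemma}\label{lem:unit}
For every $a\in\cA$, the unit $h_a\to\beta^*h_{\beta a}$ is inverted by $U$.
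\end{lemma}

\begin{proof}
Only the restrictions to $\Th\cA_0$ matter, and both split as wedges over the degree $r$. In each of $\cP$, $\cJ$ and $\cF$, the morphisms of degree $r$ between two objects form a bundle over the circle of $s\in\RR/\ZZ$. Together with $\xi$, this bundle is trivial over $[0,1]$, naturally for postcomposition with morphisms over the identity. So each summand is the homotopy pushout of $Z\leftarrow Z\vee Z\to[0,1]_+\wedge Z$, where $Z$ is its part over $s=0$. The unit respects these presentations, so it suffices to treat the parts over $s=0$.

The object $a$ has an $r$-fold cover $a'$: it is $rm$ if $a=m$, and $(rn;V)$ if $a=(n;V)$. There is an evident morphism $a\to a'$ over $z^r$, and its $\alpha$ is bijective. Precomposition with it identifies the map in question with
\[
\Sigma^\infty\Th\cA_0(a',b)\longrightarrow\Sigma^\infty\Th\cF_0(\beta a',\beta b).
\]
Smash with $S^{\Gamma(a')}$ and use $\Gamma(b)=\xi\oplus\alpha\Gamma(a')$. Naturally in $b$, the map becomes
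\[
\Sigma^\infty\cA_0(a',b)_+\wedge S^{\Gamma(b)}\longrightarrow\Sigma^\infty\cF_0(\beta a',\beta b)_+\wedge S^{\Gamma(b)}.
\]
The functor $U$ takes this to $\Sigma^\infty_+$ of the map $\colim_b\cA_0(a',b)\to\colim_b\cF_0(\beta a',\beta b)$. The source is contractible, being the colimit of a corepresentable functor. The target is contractible by Lemma \ref{lem:cofinal}.
\end{proof}

\begin{proposition}\label{prop:compare}
Restriction induces equivalences
\[
\Temp(\cP)\xleftarrow{\ \sim\ }\Temp(\cF)\xrightarrow{\ \sim\ }\Temp(\cJ)
\]
over $\Sp^{h\TT}$.
\end{proposition}

\begin{proof}
The functors $\beta_!$, $\beta^*$ and $U$ preserve colimits, so by Lemma \ref{lem:unit} every unit map is inverted by $U$. By Lemma \ref{lem:cofinal}, $\beta^*$ preserves and reflects the maps inverted by $U$. It follows that $\beta_!$ preserves them, and by a triangle identity that $U$ inverts every counit map.
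\end{proof}

From now on we identify all three with $\Temp$.

\section{The tempered structure on $\THH$}\label{sec:nerve}

\subsection{Spectral categories}

Consider the ordinary category of small categories $\cC$ enriched in orthogonal spectra for which all the spaces $\cC(x,y)(V)$ are well-based. Every spectral category has a functorial replacement, with the same objects, whose hom-spectra are cofibrant. So the condition does not affect the following two facts. Inverting the Dwyer--Kan equivalences gives $\Cat(\Sp)$ \cite{Hau}. Inverting the Morita equivalences gives $\Catperf$ \cite[Theorem 4.23]{BGT}. (These sources cover symmetric spectra, which may be exchanged for orthogonal spectra by \cite{MMSS,SS}.)

This category has a simplicial enrichment, whose cotensors are formed by applying $\Map(|K|,-)$ to each hom-spectrum. Let $\SC$ be the resulting $\infty$-category. Since there are cotensors with $\Delta^1$, it is the localization of the ordinary category at the simplicial homotopy equivalences \cite[1.3.4.7]{HA}. These are Dwyer--Kan equivalences. So we have localizations
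\[
\SC\longrightarrow\Cat(\Sp)\longrightarrow\Catperf .
\]

\subsection{The nerve}

For $\cC\in\SC$ and $j=(n;V)$, put
\[
N(\cC)(j)=\Sigma^\infty\bigvee_{c\colon\ZZ/n\to\mathrm{ob}\,\cC}\ \bigwedge_{e\in\ZZ/n}\cC(c_e,c_{e+1})(V_e).
\]
A point $(\varphi,(w_d))$ of the right side of \eqref{eq:ThJ} acts by
\[
(c,(x_e))\longmapsto\Big(c\circ\varphi,\ \big(w_{d*}(x_{\varphi(d)}\cdots x_{\varphi(d+1)-1})\big)_d\Big).
\]
Here juxtaposition is composition in $\cC$, and the empty composite is an identity. Each $x_e$ is used $r\geq1$ times, so this is a based map; it is here that diagonal maps enter. Composition in $\cC$ is associative, unital and natural for $O$, so $N(\cC)$ is a functor on $\Th\cJ$. We obtain $N\colon\SC\to\Dgm(\cJ)$.

\begin{proposition}\label{prop:THH}
There is a natural equivalence $UN(\cC)\simeq\THH(\cC)$ in $\Sp^{h\TT}$.
\end{proposition}

\begin{proof}
A levelwise well-based orthogonal spectrum $X$ is equivalent to $\colim_{V\in\cI}\Omega^V\Sigma^\infty X(V)$. So the colimit of $\Omega^{\Gamma(j)}N(\cC)(j)$ over the fiber $\cI^n$ is the derived spectrum $\bigoplus_c\bigotimes_e\cC(c_e,c_{e+1})$. In particular $UN$ inverts cofibrant replacements, and we may assume that the hom-spectra are cofibrant.

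Let $B(j)=\bigvee_c\bigwedge_e\cC(c_e,c_{e+1})$ be the cyclic bar construction, and write $(\mathrm{sh}^VX)(W)=X(V\oplus W)$. There are maps
\[
\Omega^{\Gamma(j)}N(\cC)(j)\longrightarrow\Omega^{\Gamma(j)}\mathrm{sh}^{\Gamma(j)}B(j)\longleftarrow B(j),
\]
natural in $j\in\cJ_1$. The second is a stable equivalence.

The first becomes an equivalence on colimits over $\cI^n$. Indeed, this assertion makes sense for any $n$-tuple of cofibrant spectra in place of the $\cC(c_e,c_{e+1})$, and by cell induction it suffices to treat tuples $(F_{W_e})$. For these, both colimits are $S^{-\oplus W_e}$, and the map preserves the generator given by the identity at $V=W$.

The functor $B$ is constant on the weakly contractible fibers $\cI^n$. So $UN(\cC)$ is the colimit of $B$ over the paracyclic category, which is $\THH(\cC)$. Finally, $\cJ_1\to B\TT$ factors through the category whose morphisms are the classes of pairs $(s,\varphi)$ of degree one. This is the homotopy quotient of the paracyclic category by $\TT$, that is, the cyclic category. Left Kan extension from it to $B\TT$ is the definition of the $\TT$-action on $\THH$ \cite[\S3.1]{AMR}.
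\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(1)]
The properties of $\Temp$ and $U$ were established in \S\ref{sec:index}. Let $\THHt(\cC)$ be the image of $N(\cC)$ in $\Temp$. Since $\THH$ is Morita invariant \cite{BM} and $U$ is conservative, this functor descends to $\Cat(\Sp)$ and to $\Catperf$.
\end{proof}

\section{The universal property}\label{sec:universal}

\subsection{Free categories on marked circles}

Write $y\cC=\Sigma^\infty_+\Map_\SC(-,\cC)$. Let $\cB\subset\Fun(\SC^{\mathrm{op}},\Sp)$ be generated by these objects under desuspensions and small colimits. For a cocomplete stable $\cD$, every functor $T\colon\SC\to\cD$ has a colimit-preserving extension $T_!\colon\cB\to\cD$, and $T\mapsto T_!$ is an equivalence onto the colimit-preserving functors.

The next proposition says that the natural operations on the nerve are exactly those given by $\Th\cJ$.

\begin{proposition}\label{prop:key}
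The functor $N_!\colon\cB\to\Dgm(\cJ)$ has a fully faithful left adjoint $\Lambda$.
\end{proposition}

\begin{proof}
Fix $j=(n;V)$. For $I\subset\ZZ/n$, let $Q_I$ be the spectral category with objects $\ZZ/n$ which is freely generated by maps $F_{V_e}\to Q_I(e,e+1)$ for $e\in I$. Thus $Q_I(x,x')$ is the wedge of the spectra $F_{\oplus V_e}$ over all paths from $x$ to $x'$ with edges in $I$, where the sum runs along the path. Put $Q=Q_{\ZZ/n}$. By freeness,
\[
\Map_\SC(Q_I,\cC)\simeq\coprod_c\prod_{e\in I}\cC(c_e,c_{e+1})(V_e).
\]
For $I\subset I'$ there is a functor $Q_{I'}\to Q_I$ sending the extra generators to zero. On mapping spaces it inserts basepoints.

Let $\overline Q_j\in\cB$ be the total fiber of the cube $I\mapsto yQ_I$. Then $\map(\overline Q_j,y\cC)$ is the total cofiber of the cube $I\mapsto\Sigma^\infty_+\Map_\SC(Q_I,\cC)$. Since the spaces are well-based, this is $N(\cC)(j)$. The functor $\map(\overline Q_j,-)$ is a finite colimit of evaluation functors, so it preserves colimits. Hence
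\[
\map(\overline Q_j,-)\simeq N_!(-)(j)\simeq\map(h_j,N_!(-))
\]
on all of $\cB$. As the $h_j$ generate, the left adjoint $\Lambda$ exists and $\Lambda h_j=\overline Q_j$.

Both adjoints preserve colimits. So it remains to show that the unit $h_j\to N_!\overline Q_j$ is an equivalence. Distributing smash products over wedges gives
\[
N(Q)(j')=\Sigma^\infty\bigvee_{r\geq0}\ \bigvee_{\varphi\bmod n}\ \bigwedge_{d\in\ZZ/n'}O\Big(\bigoplus_{\varphi(d)\leq e<\varphi(d+1)}V_e,\ V'_d\Big),
\]
since a closed chain of $n'$ paths with total winding number $r$ is the same as a map $\varphi$ modulo $n$. Thus $N(Q)=N_0\vee N_+$, where $N_0$ and $N_+$ are the subdiagrams with $r=0$ and $r\geq1$.

A closed chain with $r\geq1$ uses every edge. So $N(Q_I)=N_0$ for each proper subset $I$, the maps between these are identities, and the maps from $N(Q)$ are the projections. Therefore $N_!\overline Q_j\to N(Q)$ is the inclusion of $N_+$.

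The composite $h_j\to N_!\overline Q_j\to N(Q)$ classifies the point of $N(Q)(j)$ given by the identity functor of $Q$. It is therefore the map \eqref{eq:ThJ}, which is an equivalence onto $N_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(2)]
By Proposition \ref{prop:key}, both functors in $\cB\to\Dgm(\cJ)\to\Temp$ are localizations, and they preserve colimits. So, for any cocomplete stable $\cD$, restriction along $\THHt$ is a fully faithful functor
\begin{equation}\label{eq:ff}
\Fun^{\mathrm{colim}}(\Temp,\cD)\longrightarrow\Fun^{\mathrm{colim}}(\cB,\cD)\simeq\Fun(\SC,\cD).
\end{equation}
Suppose that $T\colon\SC\to\cD$ satisfies $uT\simeq\THH$. Then $uT_!\simeq UN_!$ by Proposition \ref{prop:THH}. Since $u$ is conservative, $T_!$ inverts every map that $UN_!$ inverts. In particular it inverts the counit, so $T_!\simeq T_!\Lambda N_!$. Moreover $uT_!\Lambda\simeq U$, so $T_!\Lambda$ descends to a colimit-preserving functor on $\Temp$. Hence $T$ is in the image of \eqref{eq:ff}.

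Together with the full faithfulness of \eqref{eq:ff} for $\cD$ and for $\Sp$, this proves the assertion for lifts defined on $\SC$. Every such lift inverts Morita equivalences, as $u$ is conservative. So the spaces of lifts on $\SC$, on $\Cat(\Sp)$ and on $\Catperf$ agree.
\end{proof}

The full faithfulness of \eqref{eq:ff} for $\Sp^{h\TT}$ also shows that the forgetful functor $\Temp\to\Cyc$ preserves underlying $\TT$-actions.

\subsection{The localization of stable $\infty$-categories}\label{sub:motives}

Let $\gamma\colon\Catperf\to\Mot$ be the universal localizing invariant that preserves filtered colimits. Then $\K(\cC)\simeq\map(\mathbf 1,\gamma\cC)$, where $\mathbf 1$ is the motive of finite spectra \cite{BGT}. We use two facts from \cite[Theorem 1.5 and \S2]{RSW}. The functor $\gamma$ is a localization of $\infty$-categories. Every morphism $\gamma\cC\to\gamma\cC''$ has the form $\gamma(g)^{-1}\gamma(f)$, for exact functors $f\colon\cC\to\cC'$ and $g\colon\cC''\to\cC'$ with $\gamma(g)$ invertible.

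\begin{proof}[Proof of Theorem \ref{A}(3)]
The functor $\THH$ is localizing and preserves filtered colimits \cite[Proposition 10.2]{BGT}. So it induces a conservative colimit-preserving functor on the presentable stable quotient $\Mot/\ker\THH$. Part (2) then gives a functor $\Temp\to\Mot/\ker\THH$.

Conversely, $\THHt$ is localizing and preserves filtered colimits, since this can be checked after applying $U$. It therefore induces a functor $\Mot/\ker\THH\to\Temp$. Both functors preserve colimits and commute with the functors from $\Catperf$. Colimit-preserving functors on either side are determined by their restrictions to $\Catperf$, so the two are mutually inverse.

Thus $\Temp$ is the localization of $\Mot$ at the maps inverted by $\THH$. By the second fact above, each such map is equivalent to $\gamma(f)$ for a $\THH$-equivalence $f$. The first fact now gives the result.
\end{proof}

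\part{The tempered trace}

We first derive the universal property of the trace from Part 1. We then compute with the right adjoint of $U$, and use it to compare $\TCt$ with $\TC$.

\section{The tempered trace}\label{sec:trace}

Let $q\colon\Mot\to\Temp$ be the localization of \S\ref{sub:motives}, and let $q^R$ be its fully faithful right adjoint. Regard $\K=\map(\mathbf 1,-)$ as a functor on $\Mot$. The \bit{tempered trace} is the map
\[
\K(M)\longrightarrow\map(q\mathbf 1,qM)=\TCt(qM)\simeq\K(q^RqM)
\]
induced by $q$. Equivalently, it is $\K$ of the unit $M\to q^RqM$.

\begin{proof}[Proof of Theorem \ref{B}]
(1) The composite to $\TC$ is the map on mapping spectra induced by $\THH\colon\Mot\to\Cyc$. This is the cyclotomic trace in the form of \cite[\S1.1.2]{HN}. On connective K-theory it agrees with the trace of \cite{AMR}. Indeed, by the universal property of K-theory, a natural map to $\TC$ is determined by the image of $[\Sph]$ in $\TC_0(\Sph)$, and both maps send this class to the unit.

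(2) By Theorem \ref{A}(3), $F\simeq F'q\gamma$ for a functor $F'$ on $\Temp$. As $\gamma$ is a localization, we may compute natural transformations on $\Mot$. Precomposition with $q$ is fully faithful, and precomposition with $q^R$ is left adjoint to it. Hence
\[
\Map(\K q^Rq,F'q)\simeq\Map(\K q^R,F')\simeq\Map(\K,F'q),
\]
and the composite is restriction along the unit.

(3) The unit $\gamma\cC\to q^Rq\gamma\cC$ is equivalent to $\gamma(f)$ for some exact functor $f\colon\cC\to\cC'$. Since $q$ inverts the unit, $f$ is a $\THH$-equivalence. The unit of $\gamma\cC'$ is an equivalence, hence so is the tempered trace of $\cC'$. The last assertion follows by naturality.
\end{proof}

\begin{remark}\label{rem:W}
The nerve $N(\Sph)$ is restricted from the diagram $A\mapsto\Sigma^\infty S^{A^\tau}$ on $\Th\cF$. So $\THHt(\Sph)$ is represented on $\cP$ by $m\mapsto\Sigma^\infty S^{H_m}$. This is the homotopy orbit object of $h_0(m)=\Sigma^\infty\WW_+\wedge S^{H_m}$ for the action of $\cP(0,0)$. Hence $\TCt(X)\simeq(E_0)^{h\WW}$, where $E\in\Dgm(\cP)$ is the local object representing $X$. In this sense $\TCt$ is the right derived functor of the formula that defines unstable $\TC$ in \cite{AMR}.
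\end{remark}

\section{The tempered Tate construction}\label{sec:tate}

\subsection{The free objects}

Let $P_m\in\Temp$ be the image of $\Sigma^{2m}h_m\in\Dgm(\cP)$. The structure maps of diagrams are corepresented by maps $P_{m+1}\to P_m$. The identity of $m$ gives compatible classes $\iota_m\in\pi_0UP_m$. If $E$ is the local diagram representing $X$, then $\map(P_m,X)\simeq\Omega^{2m}E_m$. So evaluation at the $\iota_m$ is an equivalence
\begin{equation}\label{eq:pro}
\colim_m\map(P_m,X)\xrightarrow{\ \sim\ }UX.
\end{equation}

\begin{lemma}\label{lem:P}
There are equivalences
\[
UP_m\simeq\bigoplus_{r\geq1}\Ind_{C_r}^{\TT}S^{-m\rb_r}
\]
in $\Sp^{h\TT}$, under which the transition maps are induced by $a\colon S^0\to S^{\rb_r}$ and $\iota_m$ generates the summand $r=1$. The map $\sigma_k$ on the $r$th summand is induced by the Tate diagonal $S^{-m\rb_r}\to(S^{-m\rb_{kr}})^{\tau C_k}$. In particular, $\sigma_r(\iota_m)$ is the image of $a^{-m}\in\pi_0(S^{-m\rb_r})^{\tau C_r}$.
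\end{lemma}

\begin{proof}
Every root of unity has complex multiplicity one both in the span of the $z^x$ with $k\leq x<k+1$ and in $\beta(1;\CC z^k)$. So we can choose isomorphisms $\beta(m)\cong\beta(1;H_m)$ in $\cF_0$ which commute with the inclusions and are the identity on invariants. They identify the tower of the $h_m$ with that of the $h_{(1;H_m)}$.

Write $T(L)$ for the free associative algebra on a spectrum $L$. The proof of Proposition \ref{prop:key} identifies $h_{(1;V)}$ with the fiber of $N(T(F_V))\to N(\Sph)$, naturally for $V$ in $O$. Thus
\[
P_m\simeq\Sigma^{2m}\fib\big(\THHt(T(S^{-2m}))\to\THHt(\Sph)\big).
\]
The transition maps are the suspension comparison maps of this reduced functor of $L=S^{-2m}$.

The weight $r$ part of the cyclic bar construction of $T(L)$ is the cyclic object freely generated by the $C_r$-spectrum $L^{\otimes r}$ in simplicial degree $r-1$. This gives the standard natural equivalence
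\[
\THH(T(L))\simeq\Sph\oplus\bigoplus_{r\geq1}\Ind_{C_r}^\TT L^{\otimes r}.
\]
The comparison map for $L^{\otimes r}$ is induced by the diagonal $S^2\to(S^2)^{\wedge r}$, which is $\Sigma^2a$.

The map $\sigma_k$ is induced by the Tate diagonals of the terms of the cyclic bar construction \cite[\S\S3.8 and 4]{AMR}. On the generator $L^{\otimes r}$ this gives the stated description. The Tate diagonal is a natural transformation of exact functors which takes $1\in\pi_0\Sph$ to $1$. So on $S^{-2m}$ it is given by $a^{-m}$.
\end{proof}

\subsection{The cofree objects}

Let $G\colon\Sp^{h\TT}\to\Temp$ be the right adjoint of $U$. As $\THH(\Sph)$ is $\Sph$ with the trivial action, we have $\TCt(GY)\simeq Y^{h\TT}$. Define
\[
\Theta Y=\fib(UGY\to Y)\in\Sp^{h\TT}.
\]
The cyclotomic structure of $GY$ gives equivariant maps
\[
\Theta Y\longrightarrow UGY\xrightarrow{\ \sigma_r\ }(UGY)^{\tau C_r}\longrightarrow Y^{\tau C_r}.
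\]
Write $\kappa\colon\Theta Y\to\prod_{r\geq2}Y^{\tau C_r}$ for their product.

\begin{lemma}\label{lem:theta}
The underlying spectrum of $\Theta Y$ is given by \eqref{eq:theta}. On homotopy groups, $\kappa$ is the canonical map from $\colim_m\prod_r$ to $\prod_r\colim_m$. In particular each $\pi_*Y^{\tau C_r}$, for $r\geq2$, is a retract of $\pi_*\Theta Y$.
\end{lemma}

\begin{proof}
By \eqref{eq:pro} and Lemma \ref{lem:P},
\[
UGY\simeq\colim_m\map_{\Sp^{h\TT}}(UP_m,Y)\simeq\colim_m\prod_{r\geq1}(Y\otimes S^{m\rb_r})^{hC_r},
\]
and the counit is the projection to the factor $r=1$. Let a class be represented by $g\colon\Sigma^nUP_m\to Y$, with components $g_r$. Its image in $\pi_nY^{\tau C_r}$ is $g^{\tau C_r}(\sigma_r\iota_m)=g_r\,a^{-m}$, as claimed.
\end{proof}

A \emph{$\ZZ$-module} in $\Sp^{h\TT}$ will mean a module over $\ZZ$ with the trivial action. Note that, for any fixed $k$, we may delete from \eqref{eq:theta} all the factors in which every $k$-fold transition map is null.

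\begin{lemma}\label{lem:vanish}
Let $Y\in\Sp^{h\TT}$.
\begin{enumerate}
\item The factors for which $r$ acts invertibly on $Y$ may be deleted from \eqref{eq:theta}. In particular $\Theta Y=0$ if $Y$ is rational.
\item If $Y$ is a $\ZZ$-module, the factors with $r$ composite may be deleted, and $Y^{\tau C_r}=0$ for these $r$. If $Y$ is also $p$-local, then $\kappa$ is an equivalence $\Theta Y\simeq Y^{\tau C_p}$.
\item If $Y$ is a $\ZZ$-module, then $\Theta(Y^{\tau C_r})=0$ for all $r\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The class of $a$ lies in $\pi_0(S^{\rb_r}[1/r])^{hC_r}=(\pi_0S^{\rb_r}[1/r])^{C_r}=0$.

(2) The class of $a$ over $\ZZ$ is the Euler class $(r-1)!\,t^{r-1}\in H^*(BC_r;\ZZ)=\ZZ[t]/(rt)$. Its square is zero when $r$ is composite. The remaining assertions follow from (1) and Lemma \ref{lem:theta}.

(3) By (2) we may assume that $r=p$ is prime. Then $Y^{\tau C_p}$ is a module over $\ZZ^{\tau C_p}$, and in particular a $p$-local $\ZZ$-module. So $\Theta(Y^{\tau C_p})\simeq(Y^{\tau C_p})^{\tau C_p}$ is a module over $(\ZZ^{\tau C_p})^{\tau C_p}$. This ring is zero, because the $C_p$-Tate constructions of $\ZZ_{hC_p}$ and $\ZZ^{hC_p}$ vanish \cite[Lemmas I.2.1 and I.2.2]{NS}.
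\end{proof}

\subsection{The formula for $\TCt$}

\begin{proposition}\label{prop:formula}
Let $X\in\Temp$ and $Y=UX$, and suppose that $\Theta\Theta Y=0$.
\begin{enumerate}
\item There is a natural fiber sequence $\TCt(X)\to Y^{h\TT}\to(\Theta Y)^{h\TT}$.
\item If also $\Theta(Y^{\tau C_r})=0$ for all $r\geq2$, then the cofiber of $\TCt(X)\to\TC(X)$ is $\fib(\kappa)^{h\TT}$.
\end{enumerate}
All of these hypotheses hold if $\Theta Y$ is rational, or if $Y$ is a $p$-local $\ZZ$-module.
\end{proposition}

\begin{proof}
(1) Let $X'$ be the cofiber of the unit $X\to GY$. After applying $U$, the unit is a section of the counit. So $UX'\simeq\Theta Y$. In the same way, the cofiber of $X'\to G\Theta Y$ has underlying spectrum $\Theta\Theta Y=0$. We obtain a fiber sequence
\[
X\longrightarrow GY\longrightarrow G\Theta Y,
\]
to which we apply $\TCt$.

(2) The Tate constructions of $UG\Theta Y\simeq\Theta Y$ vanish by Lemma \ref{lem:theta}. So $\TCt$ and $\TC$ agree on $G\Theta Y$, both being $(\Theta Y)^{h\TT}$. We may therefore replace $X$ by $GY$.

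Put $Z=UGY$. The counit induces equivalences $Z^{\tau C_r}\simeq Y^{\tau C_r}$, and the Tate constructions of these vanish by hypothesis. So \eqref{eq:TC} applies to $Z$. The composite
\[
\TCt(GY)\longrightarrow\TC(GY)\longrightarrow Z^{h\TT}\longrightarrow Y^{h\TT}
\]
is the adjunction equivalence. Hence the cofiber of the first map is the fiber of $\TC(GY)\to Y^{h\TT}$. By \eqref{eq:TC}, this is the fiber of $\sigma-\mathrm{can}$ restricted to $(\Theta Y)^{h\TT}$. There $\sigma$ is $\kappa^{h\TT}$, and $\mathrm{can}$ is null because it factors through the Tate constructions of $\Theta Y$.

The final sentence follows from Lemmas \ref{lem:theta} and \ref{lem:vanish}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Part (1) is Proposition \ref{prop:formula}(1). For (2), put $Y=\THH(\cC)$. In characteristic zero $Y$ is rational. In characteristic $p$ it is a module over $\THH(\FF_p)$ in $\Sp^{h\TT}$, and hence over $\ZZ_p$ with the trivial action \cite[\S IV.4]{NS}. In both cases Proposition \ref{prop:formula}(2) applies, and $\kappa$ is an equivalence by Lemma \ref{lem:vanish}.
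\end{proof}

The following consistency check is not used elsewhere. Its proof is the usual filtration argument for $\mathsf{TR}$ with coefficients; compare \cite{LM,KMN}.

\begin{proposition}\label{prop:bounded}
If $Y=UX$ is bounded below, then $\TCt(X)\to\TC(X)$ is an equivalence.
\end{proposition}

\begin{proof}
Let $\Cyc'$ be the $\infty$-category of cyclotomic spectra of \cite{NS}, which retains only the maps $\sigma_p$ for $p$ prime. The functor $\Cyc\to\Cyc'$ is an equivalence on bounded below objects \cite[Theorem II.6.9]{NS}. The functor $\Temp\to\Cyc'$ has a right adjoint, and it suffices to show that the unit at $X$ is an equivalence. By \eqref{eq:pro} and a triangle identity, we must show that $\colim_m\map_{\Cyc'}(P_m,X)\to Y$ is an equivalence.

Put $M_r=Y\otimes S^{m\rb_r}$. Pairing with the Tate diagonal identifies $M_{pr}^{\tau C_p}$ with $Y^{\tau C_p}\otimes S^{m\rb_r}$. By Lemma \ref{lem:P} and the equalizer formula \cite[Proposition II.1.5]{NS},
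\[
\map_{\Cyc'}(P_m,X)\simeq\fib\Big(\sigma-\mathrm{can}\colon\prod_rM_r^{hC_r}\to\prod_{p,r}(M_{pr}^{\tau C_p})^{hC_r}\Big).
\]
Give weight $r$ to the factors on the left and weight $pr$ to those on the right. This is a complete decreasing filtration. Its $r$th graded piece is the fiber of $M_r^{hC_r}\to\prod_{p\mid r}(M_r^{\tau C_p})^{hC_{r/p}}$. By \cite[Lemma II.4.1]{NS}, applied one prime at a time, this fiber is $(M_r)_{hC_r}$. The first piece is $Y$. The connectivity of the others tends to infinity with $m$, uniformly in $r$.
\end{proof}

\section{Strictness}\label{sec:strict}

We prove the three parts of Theorem \ref{D} in turn. For a rational $D\in\Sp^{h\TT}$ we will use the Gysin cofiber sequence
\begin{equation}\label{eq:gysin}
\Sigma^{-2}D^{h\TT}\longrightarrow D^{h\TT}\longrightarrow D .
\end{equation}

\subsection{The growth condition}

Let $x\in\pi_n\THH(\cC)$. By \eqref{eq:pro}, $x$ is the image of $\iota_m$ under some map $\Sigma^nP_m\to\THHt(\cC)$. By Lemma \ref{lem:P}, $\sigma_r(x)$ is then in the image of the Tate construction of a $C_r$-map $\Sigma^nS^{-m\rb_r}\to\THH(\cC)$. The source is $(n-2m(r-1))$-connective, so this map factors through the corresponding connective cover. This proves the condition.

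Now let $Y=\ZZ\oplus\bigoplus_p\Sigma^{-2p^2}\FF_p$, with the trivial action. By Lemmas \ref{lem:theta} and \ref{lem:vanish} and \S\ref{conventions}, any family of equivariant maps $\sigma_p\colon Y\to Y^{\tau C_p}$, one for each prime, defines a cyclotomic structure. The class $t^{-p^2}\in\pi_{2p^2}\FF_p^{t\TT}$ restricts to a unit of $\pi_*\FF_p^{\tau C_p}$. It gives an equivariant map $\ZZ\to(\Sigma^{-2p^2}\FF_p)^{\tau C_p}$ which is nonzero on $\pi_0$. Let $\sigma_p$ be this map on the summand $\ZZ$, and zero on the other summands.

Take $x=1\in\pi_0Y$ and any $m$. If $p^2>m(p-1)$, the projection $\tau_{\geq-2m(p-1)}Y\to\Sigma^{-2p^2}\FF_p$ is equivariantly null. So $\sigma_p(x)$ does not lift. This proves Theorem \ref{D}(1). \qed

\subsection{Complex K-theory}

Let $Y=\THH(\KU)$. The augmentation $Y\to\KU$ is equivariant for the trivial action on $\KU$. Its fiber is rational, since $Y\simeq\KU\oplus\Sigma\KU_\QQ$ as a $\KU$-algebra \cite{St}. So we may compute $\Theta Y$ and $\kappa$ with $\KU$ in place of $Y$.

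By the Thom isomorphism, $(\KU\otimes S^{m\rb_r})^{hC_r}$ is even periodic, with $\pi_0$ the completed representation ring $\KU^0(BC_r)$. The transition maps multiply by the Euler class $e_r=\prod_{0<k<r}(1-\lambda^k)$, where $\lambda$ is a faithful character. The character of $e_r$ has value $r$ at the generators of $C_r$ and value $0$ elsewhere.

If $r$ is not a prime power, then $e_r$ vanishes on every Sylow subgroup, so it is zero in $\KU^0(BC_r)$. If $r$ is a power of $p$, evaluation at a generator is a surjection $\KU^0(BC_r)\to\ZZ_p[\zeta_r]$. The class $e_r$ annihilates its kernel and acts on its target by $r$. Therefore $\Theta Y$ is even periodic, with
\[
\pi_0\Theta Y=\Big\{(x_r)\in\prod_{r=p^k>1}\QQ_p(\zeta_r)\ :\ \text{for some $m$, every $r^mx_r$ is integral}\Big\},
\]
and $\pi_0\kappa$ is the inclusion into the full product.

This group is rational, so Proposition \ref{prop:formula}(2) applies. It does not contain the sequence $(r^{-r})$, so $\fib(\kappa)$ is rational and nonzero. By \eqref{eq:gysin}, $\fib(\kappa)^{h\TT}\neq0$. This proves Theorem \ref{D}(2). \qed

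\subsection{Classes invisible to $\TC$}

For each prime $p$, let $\TT$ act by scalars on the unit sphere of $\CC^{p^2}$, and put
\[
Y_p=\map(\Sigma^\infty_+S^{2p^2-1},\FF_p).
\]
This is a $p$-local $\ZZ$-module. Since the sphere is a finite free $C_p$-complex, $Y_p^{\tau C_p}=0$. So $\Theta Y_p=0$ by Lemma \ref{lem:vanish}, and the object $X=\bigoplus_pGY_p$ of $\Temp$ has underlying spectrum $Y=\bigoplus_pY_p$.

The prime $p$ is invertible on the sum of the summands other than $Y_p$. Lemma \ref{lem:vanish} and its proof therefore show that $Y^{\tau C_r}=0$ for all $r\geq2$, and that
\[
\pi_n\Theta Y=\colim_m\prod_pH^{2m(p-1)-n}(S^{2p^2-1}/C_p;\FF_p).
\]
The transition maps multiply by $(p-1)!\,t^{p-1}$. For fixed $p$, the $p$th factor is zero once $m$ is large. For fixed $m\geq1$, the $m$th transition map is an isomorphism $\FF_p\to\FF_p$ in all but finitely many factors. Hence, for every $n\in\ZZ$,
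\[
\pi_n\Theta Y\cong\prod_p\FF_p\Big/\bigoplus_p\FF_p ,
\]
which is a nonzero rational vector space.

By \eqref{eq:TC} we have $\TC(X)\simeq Y^{h\TT}$. This has no homotopy in positive degrees, because $Y$ has none. So Proposition \ref{prop:formula}(1) gives $\pi_n\TCt(X)\cong\pi_{n+1}(\Theta Y)^{h\TT}$ for $n>0$. Since $\Theta Y$ is not bounded above, \eqref{eq:gysin} shows that infinitely many of these groups are nonzero.

By Theorem \ref{A}(3), $X\simeq\THHt(\cC)$ for some $\cC\in\Catperf$. By Theorem \ref{B}(3) we may choose $\cC$ so that its tempered trace is an equivalence. This proves Theorem \ref{D}(3). \qed

\begin{remark}\label{rem:Z}
For this $\cC$, the $\ZZ$-linear $\infty$-category $\cC\otimes\mathsf{Perf}(\ZZ)$ has topological Hochschild homology $Y'=\bigoplus_pY_p\otimes\THH(\ZZ)$. As above, $\Theta$ kills each summand and all the Tate constructions of $Y'$ vanish. Splitting off the $p$th summand shows that $p$ is invertible on $\Theta Y'$, so $\Theta Y'$ is rational. It is nonzero, since the augmentation $\THH(\ZZ)\to\ZZ$ makes $Y$ a retract of $Y'$. By Proposition \ref{prop:formula}(2) and \eqref{eq:gysin}, the map $\TCt\to\TC$ is not an equivalence on $\cC\otimes\mathsf{Perf}(\ZZ)$.
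\end{remark}

\end{document}
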